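\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\LARGE\bf Arctic curve of the six-vertex model with domain wall boundaries and with a reflecting end\par}
\vspace{30pt}
{\bf Abstract}\par\medskip
\parbox{12.5cm}{\small We prove the conjectures of Colomo--Pronko and of
Colomo--Pronko--Zinn-Justin on the arctic curve of the six-vertex model with domain
wall boundary conditions, for all positive weights with $\Delta<1$. We also obtain the
arctic curve of the model with a reflecting end for $a=b$, any $c$ and any boundary
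weights. The proof starts from the determinant representations of the partition
functions and uses no correlation inequality, so it also covers the weights for which
the model is not monotone.}
\end{center}

\section{Introduction}

The six-vertex model with domain wall boundary conditions first appeared in Korepin's
work on the norms of Bethe states \cite{Kor}, and Izergin \cite{Ize} wrote its partition
function as a determinant. Tsuchiya \cite{Tsu} found a similar formula for the lattice
with a reflecting end. Filali and Kitanine \cite{FK} showed that the same determinant
solves the trigonometric SOS model with a reflecting end, and proposed to use it for
lattice statistics with a U-turn, in the spirit of Kuperberg \cite{Kup}.

In this paper we use these determinants to describe a typical configuration of a large
lattice. The free energy with domain walls differs from the periodic one \cite{KZ,ZJ};
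its asymptotics were established rigorously in \cite{BF,BL,BB}. Behind this difference
is a phase separation. The corners of the lattice are frozen, and their boundary is
expected to converge to a deterministic \emph{arctic curve}.

A formula for this curve was conjectured by Colomo and Pronko \cite{CP} for $|\Delta|<1$,
and by Colomo, Pronko and Zinn-Justin \cite{CPZ} for $\Delta<-1$. Colomo and Sportiello
\cite{CS} rederived it by the heuristic \emph{tangent method}. To our knowledge it has
been proved in two cases. For $\Delta=0$ the model is equivalent to domino tilings of
the Aztec diamond \cite{JPS,CEP}. At the ice point $a=b=c$ Aggarwal \cite{Agg} justified
the tangent method by means of monotone couplings. For general $\Delta<1$ the behaviour
next to the sides of the square was determined by Gorin and Liechty \cite{GL}. Curves for
a reflecting end were predicted in \cite{DL,DF}.

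Here we prove the conjecture for all $\Delta<1$, and its analogue with a reflecting end
for $a=b$ (Theorem \ref{main}). We show that a positive fraction of the lattice paths, and
not only the outermost one, stays near the curve. The main difficulty is that for $c<a$
two paths gain weight by touching. Monotonicity is then lost, and the outer path might
stick to its neighbour. We exclude this by a gauge transformation which makes the
weights substochastic, similar to the one defining the stochastic six-vertex model
\cite{GS,BCG}. We then compare lattices of different sizes by adding or removing outer
paths. This gives three families of inequalities for the limiting curve, and a functional
relation satisfied by the determinants forces all of them to be equalities. The
interpretation of $Z_{N+1}/Z_N$ as the weight of one path running along the arctic curve
comes from the variational form of the tangent method \cite{CS,DGR,DR}.

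Section 2 defines the models and estimates the weight of the outer paths. Section 3
derives the asymptotics we need from the two determinant formulas and from the results of
\cite{BF,BL,BB}. In Section 4 we list the properties of the outer paths and show that
they determine the curve.

\section{Six-vertex model and osculating paths}

Consider a lattice with $N$ columns and $rN$ rows, where $r=1$ or $2$. The vertex $(x,y)$
lies in column $x$, counted from the left, and in row $y$, counted from the bottom. Each
edge is empty or occupied. At each vertex the number of occupied edges among the left and
lower ones equals the number among the right and upper ones. The vertex has weight $a$ if
none or all of its edges are occupied, $b$ if two opposite edges are occupied, and $c$
otherwise. The external edges are empty at the bottom and on the right, and occupied at
the top. On the left we impose one of two conditions.
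\begin{itemize}
\item \emph{Domain wall} ($r=1$). All left external edges are occupied.
\item \emph{Reflecting end} ($r=2$). Exactly one of the left external edges of the rows
$2i-1$ and $2i$ is occupied. The U-turn has weight $k_-$ if it is the lower one and $k_+$
if it is the upper one, where $k_\pm\ge0$ are not both zero. In this case we assume $a=b$.
\end{itemize}
Throughout, $a,b,c>0$ and $\Delta=(a^2+b^2-c^2)/2ab<1$. Up to a common factor,
\begin{equation}
a=a(t)=[\gamma-t],\qquad b=b(t)=[\gamma+t],\qquad c=[2\gamma],\qquad |t|<\gamma .
\end{equation}
Here $[x]=\sin x$ and $\gamma<\pi/2$ if $|\Delta|<1$; $[x]=x$ and $\gamma=1$ if
$\Delta=-1$; and $[x]=\sinh x$ if $\Delta<-1$. For the reflecting end $t=0$.

The occupied edges form $N$ up-right paths $\Gamma_1,\dots,\Gamma_N$. At a vertex with
four occupied edges we let the two paths touch without crossing. The path $\Gamma_i$
enters from the left in one of the rows $r(i-1)+1,\dots,ri$ and leaves through the top of
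column $N+1-i$. The empty region south-east of $\Gamma_1$ is the \emph{frozen corner}.

We divide all vertex weights by $a$ and put
\begin{equation}
\beta=b/a,\qquad s=c/a,\qquad \kappa=s^{-2},\qquad \chi=(\beta+s)^2 .
\end{equation}
The condition $\Delta<1$ means $|a-b|<c$, and therefore $\chi>1$. Let $\wt(\Gamma)$ be the
product of $\beta$ over the vertices which $\Gamma$ crosses straight, of $s$ over its
turns, and of its U-turn weight if $r=2$. Let $O_i\le 3N$ be the number of common
vertices of $\Gamma_i$ and $\Gamma_{i+1}$. A configuration has weight
$\kappa^{O_1+\dots+O_{N-1}}\prod_i\wt(\Gamma_i)$. We write $Z_N$ for the sum of these
weights and $\E_N$ for the corresponding expectation.

The paths $\Gamma_{k+1},\dots,\Gamma_N$ form a configuration $\omega$ of the same model of
size $N-k$. Hence
\begin{equation}\label{nest}
Z_N=Z_{N-k}\,\E_{N-k}W_k,\qquad
W_k(\omega)=\sum_{\Gamma_1,\dots,\Gamma_k}\kappa^{O_1+\dots+O_k}\prod_{i=1}^k\wt(\Gamma_i),
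\end{equation}
where the sum is over the outer paths compatible with $\omega$. We denote by $m$ the
column in which $\Gamma_1$ leaves row $r$ upwards, and by $\bar m$ the number of vertices
of the last column which it crosses straight.

Let $\cF$ be the set of $1$-Lipschitz functions on $[0,1+r]$ with $f(0)=0$ and
$f(1+r)=1-r$. It is compact in the uniform norm. Extend $\Gamma_i$ to a path from $(0,0)$
to $(N,rN)$ by adding steps along $x=0$ and along $y=rN$. Its \emph{profile} $f_i\in\cF$
is defined by $x-y=Nf_i\big((x+y)/N\big)$. We have $f_1\ge f_2\ge\dots$.

\subsection{The weight of a free path}

For $p\in\mathbb R$ put
\begin{equation}
H(p)=\log\Big(\beta\cosh p+\sqrt{\beta^2\sinh^2p+s^2}\Big),\qquad
z=e^{p-H(p)},\qquad w=e^{-p-H(p)} .
\end{equation}
These definitions say that the transfer matrix of one path,
\begin{equation}\label{M}
M(p)=\begin{pmatrix}\beta z& sw\\ sz&\beta w\end{pmatrix},
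\end{equation}
has Perron eigenvalue $1$. Its rows and columns label the incoming and the outgoing
direction, horizontal or vertical. Equivalently,
\begin{equation}\label{curve}
(1-\beta z)(1-\beta w)=s^2zw,\qquad 0<\beta z,\ \beta w<1 .
\end{equation}
The derivative $H'$ increases strictly from $-1$ to $1$, and
\begin{equation}\label{key}
zw=e^{-2H(p)}\le e^{-2H(0)}=\chi^{-1}<1 .
\end{equation}
The function $\sigma(v)=\inf_p\big(H(p)-pv\big)$ is continuous and strictly concave on
$[-1,1]$, with $\sigma(\pm1)=\log\beta$.

The total weight of the single paths with displacement $(x,y)$ is
\begin{equation}\label{free}
\exp\big(\Sigma(x,y)+O(\log(2+x+y))\big),\qquad
\Sigma(x,y)=(x+y)\,\sigma\Big(\frac{x-y}{x+y}\Big).
\end{equation}
Indeed, up to polynomial factors there are $\binom xj\binom yj$ paths with $2j$ or $2j+1$
turns. Stirling's formula then gives \eqref{free} with some continuous, concave,
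homogeneous exponent, and \eqref{M} shows that its Legendre transform is $H$.

For $f\in\cF$ let $\hat f\in\cF$ be its least concave majorant. We define
\begin{equation}
S(f)=\int\sigma(f')\,du,\quad C(f)=S(\hat f),\quad
L(f,p)=\int\sigma_p^+(\hat f')\,du,\quad R(f,p)=\int\sigma_p^-(\hat f')\,du,
\end{equation}
where the integrals are over $[0,1+r]$ and
\[
\sigma_p^+(v)=\inf_{q\le p}\big(H(q)-qv\big),\qquad
\sigma_p^-(v)=\inf_{q\ge p}\big(H(q)-qv\big).
\]
Uniform convergence of concave functions implies convergence of their derivatives almost
everywhere. So $C$, $L$ and $R$ are continuous on $\cF$. One of the two numbers
$\sigma_p^\pm(v)$ equals $\sigma(v)$ and the other equals $H(p)-pv$. Moreover
$\partial_p\sigma_p^+(v)=\min(H'(p)-v,0)$. Therefore
\begin{align}
L(f,p)+R(f,p)&=C(f)-\log z-r\log w,\label{sumrule}\\
\partial_pL(f,p)&=-\max_u\big(f(u)-H'(p)u\big).\label{support}
\end{align}

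For a step function $p(u)$ put $I_p(g)=\int\big(H(p(u))-p(u)g'(u)\big)du\ \ge S(g)$.
Given $\eps>0$, compactness of $[-1,1]$ provides a finite set $\Pi\subset\mathbb R$ such
that $\min_{p\in\Pi}(H(p)-pv)\le\sigma(v)+\eps/9$ for all $v$. Let $p_f(u)$ be the smallest
minimizer for $v=\hat f'(u)$. This function is non-increasing. It jumps only at points
where $\hat f$ is not locally affine, and at such points $\hat f=f$. Integration by parts
gives
\begin{equation}\label{calib}
I_{p_f}(g)\le I_{p_f}(\hat f)\le C(f)+\eps/3\qquad\text{for all } g\in\cF,\ g\ge f .
\end{equation}
In particular $C(f)=\max_{g\ge f}S(g)$. By strict concavity the only maximizer is $\hat f$.

\subsection{Adding outer paths}

The following upper bound is the step where \eqref{key} enters. It holds even though every
contact between the paths is given the additional factor $\chi>1$.

\begin{lemma}\label{upper}
For every $\eps>0$ there is $\delta>0$ such that the following holds for all large $N$. If
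$1\le k\le\delta N$, then for every choice of $\Gamma_{k+1},\dots,\Gamma_N$
\begin{equation}\label{up1}
\sum_{\Gamma_1,\dots,\Gamma_k}(\kappa\chi)^{O_1+\dots+O_{k-1}}\prod_{i=1}^k\wt(\Gamma_i)
\le e^{kN(C(f_{k+1})+\eps)} .
\end{equation}
Moreover, for every real $B$,
\begin{equation}\label{up2}
\sum_{\Gamma_1:\ C(f_1)\le B}\wt(\Gamma_1)\le e^{N(B+\eps)} .
\end{equation}
\end{lemma}

\begin{proof}
Take $\Pi$ as above. Let $p(u)$ be a non-increasing function with values in $\Pi$ and
jumps in $N^{-1}\mathbb Z$. We claim that
\begin{equation}\label{subst}
\sum_{\Gamma_1,\dots,\Gamma_k}(\kappa\chi)^{O_1+\dots+O_{k-1}}
\prod_{i=1}^k\wt(\Gamma_i)\,e^{-NI_p(f_i)}\le e^{Ak^2},
\end{equation}
where $A$ depends only on $\Pi$ and on the weights.

At a vertex on the diagonal $x+y=n$ use the value of $p$ on $(n/N,(n+1)/N)$, and on the
last diagonal use the preceding value. Let $(e_h,e_v)$ be the positive right eigenvector
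of $M(p)$. Multiply the vertex weight by $ze_h$ if its right edge is occupied and by
$we_v$ if its upper edge is occupied. Divide it by $e_h$ if its left edge is occupied and
by $e_v$ if its lower edge is occupied.

If one path enters the vertex, the weights of its two continuations now add up to $1$. If
two paths enter, there is one continuation. Including the additional factor $\chi$, its
weight is $s^2\kappa\chi\,zw\le1$ by \eqref{key}. Summing diagonal by diagonal, we see that
the total modified weight of $k$ paths with given entrances is at most $1$.

Along each path the factors $e_h,e_v$ cancel, except at its ends and at the fewer than
$|\Pi|$ jumps of $p$. The factors $z,w$ multiply to $e^{-NI_p(f_i)}$, except for the $O(k)$
steps added in the definition of $f_i$. The choices of entrances and their weights
contribute $e^{O(k)}$. This proves \eqref{subst}.

To get \eqref{up1}, take $p=p_{f_{k+1}}$ and use \eqref{calib} with $g=f_i\ge f_{k+1}$. To
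get \eqref{up2}, take $k=1$ and group the paths $\Gamma_1$ according to $p_{f_1}$. There
are at most $(3N+1)^{|\Pi|}$ groups.
\end{proof}

\begin{lemma}\label{lower}
For every $\eps>0$ there is $\delta>0$ such that for all large $N$, all $1\le k\le\delta N$
and all $\Gamma_{k+1},\dots,\Gamma_N$,
\begin{equation}\label{low1}
W_k\ge e^{kN(C(f_{k+1})-\eps)} .
\end{equation}
For $k=1$, fixed $p$ and all large $N$ we also have
\begin{equation}\label{low2}
\sum_{\Gamma_1}\kappa^{O_1}\wt(\Gamma_1)(\beta z)^{-m}\ge e^{N(L(f_2,p)-\eps)},\qquad
\sum_{\Gamma_1}\kappa^{O_1}\wt(\Gamma_1)(\beta w)^{-\bar m}\ge e^{N(R(f_2,p)-\eps)} .
\end{equation}
\end{lemma}

\begin{proof}
Let $g\in\cF$ satisfy $g\ge f_{k+1}$. We construct outer paths without contacts whose total
weight is at least $e^{kN(S(g)-\eps)}$, uniformly in $g$.

Fix a large integer $\ell$. Intersect the curve $x-y=Ng((x+y)/N)$ with the diagonals
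$x+y=0,\ell,2\ell,\dots$ and $x+y=(1+r)N$. Round the abscissas down, staying on these
diagonals. We get lattice points $Q_0=(0,0),Q_1,\dots,Q_J=(N,rN)$ with non-decreasing
coordinates. By concavity and continuity of $\sigma$, for $\ell$ large
\[
\sum_j\Sigma(Q_{j+1}-Q_j)\ge N\big(S(g)-\eps/4\big).
\]
Let $y_i$ be a row through which $\Gamma_i$ can enter with non-zero weight, and put
\[
d_i=2\ell(k+1-i),\qquad
T_i(x,y)=\big(\min(x+d_i,\,N+1-i),\ \max(y-d_i,\,y_i)\big).
\]
Let $\Gamma_i$ go straight from its entrance to $T_i(Q_0)$, then in an arbitrary way through
$T_i(Q_1),\dots,T_i(Q_J)$, and then straight up to its exit.

The two straight pieces have length $O(\ell k)$. The map $T_i$ changes the increments
$Q_{j+1}-Q_j$ by a total of $O(\ell k)$. By continuity and homogeneity, for each $\eps'>0$
there is $A'$ such that $|\Sigma(X)-\Sigma(X')|\le\eps'\ell+A'|X-X'|$ for increments of at
most $\ell$ steps. Choose first $\eps'$ small, then $\ell$ large, and then $\delta$ small.
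By \eqref{free}, the total weight of the allowed paths $\Gamma_i$ is at least
$e^{N(S(g)-\eps)}$.

Suppose that $\Gamma_i$ and $\Gamma_{i+1}$ have a common vertex $V$, where $i\le k$. Then
$V$ lies above row $y_i$ and to the left of column $N+1-i$. So $V=Q+(d_i,-d_i)$ for a point
$Q$ in one of the boxes with opposite corners $Q_j,Q_{j+1}$. On the other hand, $V$ lies
weakly north-west of $Q'+(d_{i+1},-d_{i+1})$, where $Q'$ is in one of these boxes, or on
$\Gamma_{k+1}$ if $i=k$. Thus $Q'$ is at least $2\ell$ to the right of $Q$ and at least
$2\ell$ below it. Since $g$ is $1$-Lipschitz, the quantity $x-y-Ng((x+y)/N)$ is larger at
$Q'$ than at $Q$ by at least $4\ell$. But its modulus is at most $\ell+2$ in the boxes, and
it is non-positive on $\Gamma_{k+1}$. So there are no contacts, and the choice
$g=\hat f_{k+1}$ gives \eqref{low1}.

For \eqref{low2}, put $v=H'(p)$ and let $u_0$ maximize $\hat f_2(u)-vu$. Take
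\[
g(u)=\min\big(u,\ \hat f_2(u_0)+v(u-u_0)\big)\quad(u\le u_0),\qquad
g(u)=\hat f_2(u)\quad(u\ge u_0).
\]
This curve follows the bottom side up to some $u_1\le u_0$, then a tangent to $\hat f_2$,
and then $\hat f_2$ itself. We have $\sigma(1)-\log(\beta z)=H(p)-p$ and
$\sigma(v)=H(p)-pv$. Hence $S(g)-u_1\log(\beta z)=L(f_2,p)$. The paths constructed above
have $m\ge u_1N-\ell$, and $\beta z<1$. This proves the first inequality. For the second
one, follow $\hat f_2$ up to $u_0$, then the tangent, and then the right side.
\end{proof}

\section{Partition functions}

Put $\varphi(t)=c/\big(a(t)b(t)\big)$. We write $\cZ_N$ for the inhomogeneous partition
functions, whose weights are not divided by $a$.

For domain walls, give the vertex in row $i$ and column $j$ the parameter
$t=\lambda_i+\mu_j$. Izergin's formula \cite{Ize} is
\begin{equation}\label{IK}
\cZ_N=\frac{\prod_{i,j}a(\lambda_i+\mu_j)\,b(\lambda_i+\mu_j)}
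{\prod_{i<j}[\lambda_j-\lambda_i][\mu_j-\mu_i]}\,\det\varphi(\lambda_i+\mu_j).
\end{equation}

For the reflecting end, give the vertices of column $j$ in the rows $2i-1$ and $2i$ the
parameters $\mu_j+\lambda_i$ and $\mu_j-\lambda_i$. Give the $i$-th U-turn the weights
\[
k_-(\lambda_i)=k(\lambda_i-\gamma),\qquad k_+(\lambda_i)=k(\gamma-\lambda_i),\qquad
k(x)=\frac{k_+[\gamma+x]+k_-[\gamma-x]}{c}.
\]
Note that $k_\pm(0)=k_\pm$ and that $k(x)>0$ for $|x|<\gamma$. Tsuchiya's formula
\cite{Tsu} (see also \cite{Kup}, and \cite{FK} for the SOS version) is
\begin{equation}\label{Ts}
\cZ_N=\frac{\prod_i[2\gamma-2\lambda_i]\,k(-\mu_i)\ \prod_{i,j}D_{ij}}
{\prod_{i<j}\big([\lambda_j]^2-[\lambda_i]^2\big)\big([\mu_j]^2-[\mu_i]^2\big)}\,
\det\frac{c}{D_{ij}},\qquad
D_{ij}=\prod_\pm a(\mu_j\pm\lambda_i)\,b(\mu_j\pm\lambda_i).
\end{equation}

In all three regimes $\varphi(t)=\int e^{tx}\,\mathfrak m(dx)$ for $|t|<\gamma$, where
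$\mathfrak m$ is an even positive measure with infinite support \cite{ZJ,BB}. Let $P_n(x;t)$
be the monic orthogonal polynomials for $e^{tx}\mathfrak m(dx)$, and let $h_n(t)$ be their
squared norms. Put
\begin{equation}
\alpha=\frac{\pi}{2\gamma},\qquad
\Theta(x)=\frac{\theta_1(\alpha x)}{\alpha\,\theta_1'(0)},\qquad
\rho(x)=\log\frac{\Theta(x)}{[x]}\quad(0<x<2\gamma).
\end{equation}
The Jacobi theta functions have nome $e^{-\pi\alpha}$ if $\Delta<-1$. If $\Delta\ge-1$ the
nome is $0$, so that $\Theta(x)=\alpha^{-1}\sin\alpha x$ and $\theta_4=1$. In all cases
\begin{equation}\label{cross}
\Theta(2\gamma-x)=\Theta(x).
\end{equation}
We use the following result of Bleher and Fokin \cite{BF} for $|\Delta|<1$, of Bleher and
Bothner \cite{BB} for $\Delta=-1$, and of Bleher and Liechty \cite{BL} for $\Delta<-1$. As
$n\to\infty$, uniformly for $t$ in compact subsets of $(-\gamma,\gamma)$,
\begin{equation}\label{BFL}
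B_n:=\frac{h_n}{h_{n-1}}=B_n^0\,(1+o(1)),\qquad
B_n^0=\frac{n^2}{\Theta(\gamma+t)^2}\,
\frac{\theta_4((n+1)\phi)\,\theta_4((n-1)\phi)}{\theta_4(n\phi)^2},
\end{equation}
where $\phi=\alpha(\gamma+t)$. Since $\theta_4$ is bounded above and away from zero on the
real line, it follows that $h_n=n!^2\,\Theta(\gamma+t)^{-2n}e^{o(n)}$.

\begin{lemma}\label{Psi}
For $-\gamma<t<\nu<\gamma$,
\[
\Psi_n(t,\nu):=\int P_n(x;t)\,e^{\nu x}\,\mathfrak m(dx)
=n!\left(\frac{\Theta(\nu-t)}{\Theta(\gamma+t)\,\Theta(\gamma+\nu)}\right)^{n}e^{o(n)} .
\]
\end{lemma}

\begin{proof}
Differentiating the orthogonality relations gives the Toda equation
$\partial_tP_n=-B_nP_{n-1}$. Also $\Psi_n(\nu,\nu)=0$ for $n\ge1$. Hence
\begin{equation}\label{iter}
\Psi_n(t,\nu)=\int_t^\nu B_n(t')\,\Psi_{n-1}(t',\nu)\,dt',\qquad \Psi_0=\varphi(\nu)>0 .
\end{equation}
With $\phi'=\alpha(\gamma+\nu)$, put
\[
\Psi_n^0(t,\nu)=n!\left(\frac{\Theta(\nu-t)}{\Theta(\gamma+t)\,\Theta(\gamma+\nu)}\right)^{n}
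\frac{\theta_4(n\phi+\phi')}{\theta_4(n\phi)} .
\]
Then $\partial_t\Psi^0_n=-B_n^0\Psi^0_{n-1}$. After division by $\Psi_n^0$, this equation is
the classical addition formula
\[
\frac{\theta_1'}{\theta_1}(u)+\frac{\theta_1'}{\theta_1}(v)+\frac{\theta_4'}{\theta_4}(y)
-\frac{\theta_4'}{\theta_4}(y+u+v)
=\frac{\theta_1'(0)\,\theta_1(u+v)\,\theta_4(y+u)\,\theta_4(y+v)}
{\theta_1(u)\,\theta_1(v)\,\theta_4(y)\,\theta_4(y+u+v)}
\]
at $u=\phi$, $v=\phi'-\phi$, $y=n\phi$. So $\Psi_n^0$ satisfies the recursion \eqref{iter}
with $B_n^0$ in place of $B_n$, and $\Psi_0^0>0$ does not depend on $t$. All integrands are
positive. By induction,
\[
\Big|\log\frac{\Psi_n}{\Psi^0_n}\Big|\le\Big|\log\frac{\Psi_0}{\Psi^0_0}\Big|
+\sum_{j=1}^n\ \sup_{[t,\nu]}\Big|\log\frac{B_j}{B_j^0}\Big| ,
\]
which is $o(n)$ by \eqref{BFL}.
\end{proof}

The curve \eqref{curve} has the parametrization
\begin{equation}\label{param}
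z=\frac{[\bar\xi\,]}{[2\gamma-\bar\xi\,]},\qquad w=\frac{[\xi]}{[2\gamma-\xi]},\qquad
\xi+\bar\xi=\gamma-t,\qquad \xi,\bar\xi>0 .
\end{equation}
Indeed, $1-\beta z=s[\xi]/[2\gamma-\bar\xi\,]$ and $1-\beta w=s[\bar\xi\,]/[2\gamma-\xi]$. We
have
\begin{equation}\label{Phi}
\partial_\xi\log w=\Phi(\xi),\qquad \partial_\xi\log z=-\Phi(\bar\xi\,),\qquad
\Phi(x)=\frac{c}{[x][2\gamma-x]} .
\end{equation}
So $p=\frac12\log(z/w)$ decreases from $+\infty$ to $-\infty$ with non-zero derivative as
$\xi$ runs over $(0,\gamma-t)$. Put
\[
C_0=-2\rho(\gamma+t),\qquad L_0(\xi)=\rho(\xi)-\rho(\gamma+t)-\rho(\gamma+t+\xi),
\]
\begin{equation}\label{stars}
C_*=rC_0,\qquad L_*(p)=rL_0(\xi)+(r-1)\log z,\qquad R_*(p)=rL_0(\bar\xi\,).
\end{equation}
By \eqref{cross}, $\rho(\xi)-\rho(2\gamma-\xi)=-\log w$ and
$\rho(\bar\xi\,)-\rho(2\gamma-\bar\xi\,)=-\log z$. Since $\gamma+t+\xi=2\gamma-\bar\xi$, this
gives
\begin{equation}\label{sumstar}
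L_*(p)+R_*(p)=C_*-\log z-r\log w ,
\end{equation}
which has the same form as \eqref{sumrule}.

\begin{prop}\label{exact}
For both boundary conditions $Z_{N+1}/Z_N=e^{NC_*+o(N)}$, and for every $p$
\[
\E_N(\beta z)^{-m}\le e^{N(L_*(p)-C_*)+o(N)},\qquad
\E_N(\beta w)^{-\bar m}\le e^{N(R_*(p)-C_*)+o(N)} .
\]
\end{prop}

\begin{proof}
For $t<\nu<\gamma$ put $Y_n=n!\,\Psi_n(t,\nu)\big/\big([\nu-t]^n\,h_n(t)\big)$. By Lemma
\ref{Psi},
\[
\big(b(\nu)/b\big)^nY_n=e^{n(L_0(\nu-t)-C_0)+o(n)} .
\]

The homogeneous limit of \eqref{IK} is a Hankel determinant, and
$\cZ_N=(ab)^{N^2}\prod_{n<N}h_n/n!^2$. If one row or one column keeps the parameter $\nu$,
the determinant of the moments has one row replaced by $\varphi^{(j)}(\nu)$. This
multiplies $\cZ_N$ by $\big(a(\nu)b(\nu)/ab\big)^NY_{N-1}$.

In \eqref{Ts} we use
\[
\frac{c}{D_{ij}}=\frac{\varphi(\mu_j+\lambda_i)-\varphi(\mu_j-\lambda_i)}{[2\lambda_i][2\mu_j]}
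=2\int\frac{\sinh\lambda_ix}{[2\lambda_i]}\,\frac{\sinh\mu_jx}{[2\mu_j]}\,\mathfrak m(dx).
\]
In the expansion of $\sinh(\lambda x)/[2\lambda]$ in powers of $[\lambda]^2$, the
coefficient of $[\lambda]^{2n}$ is an odd polynomial in $x$ with leading term
$x^{2n+1}/\big(2(2n+1)!\big)$. So the limit $\lambda_i,\mu_j\to0$ is
\[
\cZ_N=\Big(\frac{c\,k(0)}2\Big)^{N}a^{4N^2}\prod_{n<N}\frac{h_{2n+1}(0)}{(2n+1)!^2}.
\]
Keeping one $\lambda_i$ or one $\mu_j$ equal to $\nu$ multiplies it by
$\big(a(\nu)b(\nu)/a^2\big)^{2N}Y_{2N-1}$ and by a positive constant independent of $N$.

Since $Z_N=a^{-rN^2}\cZ_N$, the asymptotics of $h_n$ give the first assertion in both
cases. In both cases one inhomogeneity $\nu$ multiplies the partition function by
\begin{equation}\label{ratio}
\big(a(\nu)/a\big)^{rN}\,e^{rN(L_0(\nu-t)-C_0)+o(N)} .
\end{equation}

Give the last column the parameter $\nu=t+\bar\xi$, so that $a(\nu)/b(\nu)=w$. This column
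contains $\bar m$ vertices of type $b$, one of type $c$, and otherwise vertices of type
$a$. So \eqref{ratio} equals $(a(\nu)/a)^{rN-1}\,\E_N(\beta w)^{-\bar m}$, which proves the
estimate for $\bar m$. For $r=1$ the estimate for $m$ follows in the same way from the
bottom row, with $\nu=t+\xi$ and $a(\nu)/b(\nu)=z$.

For $r=2$ we have $\beta=1$, and we take $\lambda_1=\nu=\xi$. All weights remain positive.
Fix the configuration above row $2$, and hence $m$. The homogeneous weight of the two
bottom rows is at most $\mathrm{const}\cdot N a^{2N}$. Their inhomogeneous weight is at
least that of the path which enters in row $1$ and turns only in column $m$. This weight is
$\mathrm{const}\cdot(a(\nu)b(\nu))^Nz^{-m}$. Together with \eqref{ratio} this gives
$\E_Nz^{-m}\le z^N e^{2N(L_0(\xi)-C_0)+o(N)}$, as required.
\end{proof}

\section{Arctic curve}

We call a sequence of events \emph{unlikely} if their probabilities are at most $e^{-c'N}$
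for some $c'>0$ and all large $N$. Put $K=\max(\log\kappa,0)$. For every $\eps>0$ the outer
paths have the following properties.

\begin{enumerate}[i)]
\item \emph{The event $O_1>\eps N$ is unlikely.}

Fix $k\ge2$ and condition on $\Gamma_{k+1},\dots,\Gamma_N$. The conditional expectation of
$\chi^{O_1+\dots+O_{k-1}}\kappa^{-O_k}$ is the left side of \eqref{up1} divided by $W_k$. By
\eqref{up1} and \eqref{low1} it is at most $e^{o(N)}$, uniformly in the conditioning. Let
$\eps'\in(0,1)$ and $J\ge3$ be fixed. By Markov's inequality, outside an unlikely event
\[
(O_1+\dots+O_{k-1})\log\chi\le KO_k+\eps'N\qquad(2\le k\le J).
\]
The case $k=J$, with $O_J\le3N$, shows that some $j\in\{2,\dots,J-1\}$ satisfies
\[
O_j\le\frac{(3K+1)N}{(J-2)\log\chi}.
\]
The case $k=j$ gives $O_1\log\chi\le KO_j+\eps'N$. Since $\chi>1$, it remains to take $J$
large and $\eps'$ small.

\item \emph{The event $C(f_1)<C_*-\eps$ is unlikely.}

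By \eqref{nest}, the probability that this event occurs together with $O_1\le\eps'N$ is at
most
\[
\frac{Z_{N-1}}{Z_N}\,e^{K\eps'N}\sum_{\Gamma_1:\ C(f_1)<C_*-\eps}\wt(\Gamma_1).
\]
By \eqref{up2} and Proposition \ref{exact} this is at most $e^{(K\eps'-\eps)N+o(N)}$. Take
$\eps'$ small and use i).

\item \emph{For each $p$, the events $L(f_1,p)>L_*(p)+\eps$ and $R(f_1,p)>R_*(p)+\eps$ are
unlikely.}

Add one outer path to the lattice of size $N$. The former profile $f_1$ becomes $f_2$, up to
an error $O(1/N)$. By \eqref{low2} and Proposition \ref{exact},
\[
\E_N\,e^{NL(f_1,p)}\le e^{o(N)}\,\frac{Z_{N+1}}{Z_N}\,\E_{N+1}(\beta z)^{-m}
\le e^{NL_*(p)+o(N)} .
\]
Now apply Markov's inequality. The proof for $R$ is the same.

\item \emph{If $\delta>0$ is small enough and $k=\lfloor\delta N\rfloor$, the event
$C(f_{k+1})>C_*+\eps$ is unlikely.}

Let $\omega$ be the configuration formed by $\Gamma_{k+1},\dots,\Gamma_N$. Applying
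\eqref{nest} to the sizes $N$ and $N+k$, we get
\[
\E_N\,\frac{W_{2k}(\omega)}{W_k(\omega)}=\frac{Z_{N+k}}{Z_N}\le e^{kN(C_*+\eps/4)}
\]
for small $\delta$ and large $N$. We bound $W_k$ from above by $e^{3KN}$ times the left side
of \eqref{up1}. We bound $W_{2k}$ from below by \eqref{low1} in the lattice of size $N+k$,
where the profile of the outer path of $\omega$ differs from $f_{k+1}$ by $O(\delta)$. As $C$
is uniformly continuous, $W_{2k}/W_k\ge e^{kN(C(f_{k+1})-\eps/2)}$ for small $\delta$ and
large $N$. Markov's inequality completes the proof.
\end{enumerate}

\begin{lemma}\label{unique}
There is exactly one $f_*\in\cF$ such that
\begin{equation}\label{cond}
C(f_*)\ge C_*,\qquad L(f_*,p)\le L_*(p),\qquad R(f_*,p)\le R_*(p)\qquad\text{for all }p .
\end{equation}
It is concave and satisfies
\begin{equation}\label{tang}
\max_u\big(f_*(u)-H'(p)u\big)=-L_*'(p),
\end{equation}
where the maximum is attained at a single point. It is also the only $f\in\cF$ with
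$f\le f_*$ and $C(f)\le C_*$.
\end{lemma}

\begin{proof}
A profile which violates \eqref{cond} lies in one of the open sets
\begin{equation}\label{open}
\{C<C_*-\eps\},\qquad\{L(\cdot,p)>L_*(p)+\eps\},\qquad\{R(\cdot,p)>R_*(p)+\eps\},
\end{equation}
with $\eps>0$ and $p\in\mathbb R$. If \eqref{cond} had no solution, finitely many of these
sets would cover the compact space $\cF$. This contradicts ii) and iii).

Let $f$ be a solution. By \eqref{sumrule} and \eqref{sumstar},
\[
0\le C(f)-C_*=\big(L(f,p)-L_*(p)\big)+\big(R(f,p)-R_*(p)\big)\le0 .
\]
So all the inequalities in \eqref{cond} are equalities. Differentiating $L(f,p)=L_*(p)$ and
using \eqref{support}, we get \eqref{tang}. This is the Legendre transform of $\hat f$ at all
slopes $v=H'(p)\in(-1,1)$, so it determines $\hat f$.

The right side of \eqref{tang} is differentiable in $v$. Hence the maximizer is unique, and
$\hat f$ has no affine piece with slope in $(-1,1)$. Suppose that $f<\hat f$ on a maximal
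interval. Then $\hat f$ is affine there and equals $f$ at both ends. Its slope must be
$\pm1$, and the Lipschitz condition forces $f=\hat f$ on the interval. This contradiction
shows that $f=\hat f$, and proves uniqueness.

Finally, let $f\le f_*$ and $C(f)\le C_*=S(f_*)$. Then $f_*$ maximizes $S$ among the profiles
above $f$, so $\hat f=f_*$. The argument just given shows again that $f=\hat f$.
\end{proof}

We can now state the result. Coordinates are rescaled by $1/N$, so the lattice fills
$[0,1]\times[0,r]$.

\begin{thm}\label{main}
Let $a,b,c>0$ and $\Delta<1$. Consider the six-vertex model with domain wall boundary
conditions $(r=1)$, or with a reflecting end and $a=b$ $(r=2)$. Let $\mathcal A$ be the
envelope of the lines
\begin{equation}\label{lines}
(x+r-1)\,\Phi(\gamma-t-\xi)-y\,\Phi(\xi)=r\big(\rho'(\xi)-\rho'(\gamma+t+\xi)\big),
\qquad 0<\xi<\gamma-t,
\end{equation}
completed along the bottom and right sides to a curve from $(0,0)$ to $(1,r)$.

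For every $\eps>0$ there are $\delta,c'>0$ such that, for all large $N$ and with probability
at least $1-e^{-c'N}$, each of the paths $\Gamma_1,\dots,\Gamma_{\lfloor\delta N\rfloor}$ is
within Hausdorff distance $\eps$ of $\mathcal A$. In particular, the boundary of the frozen
corner converges to $\mathcal A$.
\end{thm}

\begin{proof}
We first identify the curve $x-y=f_*(x+y)$. With $v=H'(p)$ we have
\[
f_*(u)-vu=(1-v)x-(1+v)y=x\,\partial_p\log z+y\,\partial_p\log w .
\]
Multiply \eqref{tang} by $-dp/d\xi>0$ and use \eqref{Phi}. The maximum of
$x\,\Phi(\bar\xi\,)-y\,\Phi(\xi)$ over the curve is then $\partial_\xi L_*$. By \eqref{stars},
the supporting lines of the curve are therefore the lines \eqref{lines}. Each of them touches
the curve at one point, which is the corresponding point of the envelope. These points sweep
out an arc. Before the arc $f_*'=1$ and after it $f_*'=-1$. So the curve is $\mathcal A$.

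By Lemma \ref{unique} and compactness, there is $\eps'\in(0,\eps)$ such that
\[
f\le f_*+\eps'\quad\text{and}\quad C(f)\le C_*+\eps'\qquad\Longrightarrow\qquad
\|f-f_*\|\le\eps .
\]
The compact set $\{\|f-f_*\|\ge\eps'\}$ is covered by finitely many of the sets \eqref{open}.
By ii) and iii), the event $\|f_1-f_*\|\ge\eps'$ is unlikely. Take $\delta$ from iv), applied
with $\eps'$, and let $k=\lfloor\delta N\rfloor$. Outside an unlikely event we have
$f_{k+1}\le f_1\le f_*+\eps'$ and $C(f_{k+1})\le C_*+\eps'$. Hence
$\|f_{k+1}-f_*\|\le\eps$, and the profiles $f_1,\dots,f_k$ lie between $f_{k+1}$ and $f_1$.
The steps added to the paths in the definition of the profiles have length $O(\delta)$, so the
statement about the Hausdorff distance follows.
\end{proof}

The other corners follow by symmetry. Reflect the lattice in a horizontal axis and exchange
empty and occupied vertical edges. This preserves both boundary conditions, and exchanges $a$
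with $b$ and $k_+$ with $k_-$. For domain walls there is a second such symmetry, with a
vertical axis. We thus obtain all four arcs for domain walls and both arcs for the reflecting
end.

For comparison with the literature, take $r=1$ and measure $x$ from the right side. For
$|\Delta|<1$ equation \eqref{lines} becomes
\begin{equation}
x\,\Phi(\bar\xi\,)+y\,\Phi(\xi)=\cot\xi+\cot\bar\xi-\alpha\cot\alpha\xi
+\alpha\cot\alpha(\gamma+t+\xi),
\end{equation}
which is the formula conjectured in \cite{CP}. For $\Delta<-1$ the first two cotangents are
replaced by $\coth$ and the last two by $\theta_1'/\theta_1$, as conjectured in \cite{CPZ}.

For the reflecting end, \eqref{lines} shows that the curve does not depend on $k_\pm$. It is
the right half of the domain wall curve with the same weights, under the map
$(x,y)\mapsto(2x-1,2y)$. For $a=b=c$ and $k_+k_-=0$ the configurations are the vertically
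symmetric alternating sign matrices \cite{Kup}, and we obtain the curve predicted in
\cite{DL}.

\section*{Conclusion}

We have determined the arctic curve of the six-vertex model with domain walls throughout the
disordered and antiferroelectric regimes and on the line between them. We have done the same
for the model with a reflecting end and $a=b$. Since a positive fraction of the paths follows
the curve, it also bounds the macroscopic frozen region. Integrability is used only in
Proposition \ref{exact}; the rest of the proof needs the nesting property \eqref{nest}, the
inequality $b+c>a$ and the relation \eqref{sumstar}.

Several questions remain open. For a reflecting end with $a\ne b$ the determinant \eqref{Ts}
no longer reduces to a Hankel determinant, and we have not treated this case; its curve is
predicted in \cite{DF}. The SOS model of \cite{FK} has the same determinant, but its weights
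depend on the height, so Lemma \ref{upper} would have to be adapted. Our method also gives no
information on the fluctuations around the curve, or on the inner boundary of the
antiferroelectric region for $\Delta<-1$.

\end{document}
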